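\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ds}{/\!\!/}
\newcommand{\ts}{/\!\!/\!\!/}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\ty}[1]{\mathsf{#1}}
\DeclareMathOperator{\rk}{rk}
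\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title{Duality of hyperspherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the duality of hyperspherical varieties predicted by
Ben-Zvi, Sakellaridis and Venkatesh, and prove that it is an involution.
It is defined, for any connected reductive group, on all hyperspherical
varieties which are anomaly free and equivariantly simply connected.
No polarization is needed. The duality exchanges degrees of monopole
operators with degrees of covariants. For cotangent bundles of spherical
varieties it agrees with the known combinatorial construction.
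\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group with Langlands dual
$G^\vee$. The modules over Coulomb branches which Braverman, Finkelberg
and Nakajima identify with line bundles in \cite{BFN3} are costalks of a
ring object on the affine Grassmannian of the flavor group \cite{BFN2}.
If the flavor group is $G$, the derived Satake equivalence turns the ring
object into an affine Hamiltonian $G^\vee$-variety. For the ring object of
a $G$-variety $M=T^*X$ this is the $S$-dual of $M$, a notion due to
Gaiotto and Witten \cite{GW}. The $S$-dual is usually singular. Nakajima
\cite[\S1]{Na} points out that even when it is smooth, it is not clear why
the operation should be a duality.

Ben-Zvi, Sakellaridis and Venkatesh proposed a class on which it should be
one. They expect a bijection $M\leftrightarrow M^\vee$ between anomaly free
\emph{hyperspherical} varieties for $G$ and for $G^\vee$
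\cite[\S5.3]{BZSV}. The conjectures of relative Langlands duality are
statements about such pairs; see also \cite{BFT2}. They construct $M^\vee$
when $M$ is a possibly twisted cotangent bundle, from the combinatorics of
spherical varieties \cite{Sa,SV,KS}. The result is in general not of this
form, so their construction cannot be applied twice. Particular families
have been treated by sheaf theory \cite{BFT1,BDFRT,Gi,Di,Me,CDMN}, and
lists of examples and expected duals are given in \cite{GaW,MWZ,TWZ}. To
our knowledge no general construction of the bijection has been given.

In this paper we construct it. A hyperspherical variety $M$ is a vector
bundle over an affine homogeneous space $G/H$. We call $M$
\emph{admissible} if $H$ is connected and $M$ is anomaly free
(Definition~\ref{def:adm}). We attach two piecewise linear functions to
$M$. The first is defined on coweights of a maximal torus $T_H$ of $H$:
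\[
 \Delta_M(\lambda)=\frac12\sum_{\chi}|\chi(\lambda)|
 -\sum_{\alpha>0}|\alpha(\lambda)|.
\]
Here $\chi$ runs over the weights of the tangent space at the base point,
and $\alpha$ over the positive roots of $G$. By the monopole formula
\cite{BFN1,BFN2}, this is the degree in which a monopole operator of charge
$\lambda$ should occur on the $S$-dual. The second function $d_M$ is
defined on weights of a quotient $A$ of a maximal torus of $G$. It
measures the least degree of a covariant of weight $\lambda$ on $M$
itself. We put $\sigma(M)=(T_H,\Delta_M)$ and $\gamma(M)=(A^\vee,d_M)$.

Our main result, Theorem~\ref{thm:main}, is the following. \emph{For every
admissible $G$-variety $M$ there is a unique admissible $G^\vee$-variety
$M^\vee$ such that}
\[
 \sigma(M^\vee)=\gamma(M),\qquad \gamma(M^\vee)=\sigma(M).
\]
\emph{In particular $M^{\vee\vee}\cong M$.} For $M=T^*X$ the variety
$M^\vee$ is the one defined in \cite[\S4]{BZSV} (Theorem~\ref{thm:sph}).

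As in \cite{BFN1,BFN3}, we work with local models at general points of
hyperplanes. For Hamiltonian varieties this technique is due to Knop
\cite{Kn1,Kn3} and Losev \cite{Lo1,Lo2}. The idea of assembling a dual
group from subgroups of rank one is taken from \cite{SV,KS}, and that of
collecting weights from rank one situations from \cite{Sa}. The additional
ingredient is that $d_M$ is compatible with restriction to fixed points of
tori. We do not classify hyperspherical varieties. We do use three known
lists: affine homogeneous spaces of rank one, irreducible multiplicity
free symplectic representations, and reductive spherical subgroups of full
rank in simple groups.

Here is the plan. In \S\ref{sec:models} we show that admissible varieties
are closed under passing to local models and to fixed points. In
\S\ref{sec:deg} we define $d_M$ and prove the restriction formula. Rank
one is treated in \S\ref{sec:one}. We construct $M^\vee$ in
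\S\ref{sec:dual} and prove the main theorem in \S\ref{sec:rec}. The
comparison for cotangent bundles is made in \S\ref{sec:sph}.

\begin{Remark}
Our anomaly condition is Witten's, which is used for representations in
\cite{BDFRT}. The condition proposed in \cite[\S5.1]{BZSV} is that
$c_2(TM)\in H^4_G(M,\mathbb Z)$ be a square modulo $2$. It implies ours,
but the duality does not preserve it. Indeed it holds for $T^*(G/\SO_6)$
with $G=(\Spin_6\times\Spin_7)/\mu_2$. The dual of this Gross--Prasad
space is the representation $\CC^6\otimes\CC^6$ of the semisimple group
$(\SO_6\times\Symp_6)/\mu_2$, whose $c_2$ takes the odd value $-9$ on the
coweight $(\frac12,\dots,\frac12)$.
\end{Remark}

\begin{Remark}
We do not treat disconnected $H$. For cotangent bundles $H$ is
automatically connected. We also do not compare $M^\vee$ with the sheaf
theoretic $S$-dual, nor with the recipe of \cite{BZSV} for twisted
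cotangent bundles.
\end{Remark}

\subsection*{Notation}
We fix a maximal torus $T\subset G$ with Weyl group $W$, so that
$\operatorname{Lie}T^\vee=\ft^*$. We identify $\fg$ with $\fg^*$ by an
invariant form which is positive definite on coweights. The centralizer of
$a$ is $G_a$. A point of a rational subspace is \emph{generic} if it lies
in no smaller rational subspace. For a rational line $\ell$, a primitive
vector on it is denoted by $u_\ell$. For a self-dual representation $E$ of
a torus, or its multiset of weights, $|E|$ is the function
$\frac12\sum_\chi|\chi|$ on coweights. The irreducible representation with
extremal weight $\lambda$ is $V_\lambda$. The complex sphere
$\SO_{n+1}/\SO_n$ is $S^n$.

\section{Hyperspherical varieties and their local models}
\label{sec:models}

\subsection{Models}
Let $H\subset G$ be a reductive subgroup, $(e,h,f)$ a possibly zero
$\fsl_2$-triple centralized by $H$, and $S$ a symplectic representation of
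$H$. The \emph{model} attached to $(H,e,S)$ is
\[
 M=\bigl(G\times(e+\fg^f)\times S\bigr)\ts H\cong G\times^HV,
 \qquad V=S\oplus\fg^f/\fh .
\]
It is a smooth affine symplectic variety with moment map $\mu$ and base
point $o=[1,0]$. The Kazhdan action on the slice and the scalar action on
$S$ give a grading in which $\mu$ and the symplectic form have degree $2$.
We write $q\colon M\to M\ds G$ for the quotient map. The grading contracts
$M\ds G$ to $q(o)$, and $M$ determines $(H,e,S)$ up to conjugacy.

The model is \emph{coisotropic} if $M\ds G\to\fg^*\ds G$ is generically
finite over its image. By \cite[\S3.5, Th.~3.6.1]{BZSV}, hyperspherical
varieties are the same as coisotropic models with connected generic
stabilizer. The \emph{rank} of $M$ is $\dim M\ds G$. We say that $M$ is
\emph{full} if $\rk H=\rk G$.

A \emph{datum} for $G$ is a subtorus $T'\subset T$ together with a function
$\sum_\ell c_\ell|u_\ell|$ on $X_*(T')$, where $\ell$ runs over finitely
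many lines of characters of $T'$. The coefficients $c_\ell$ are determined
by the function. Data are considered up to $W$. The \emph{germ} at
$s\in\ft'$ is the datum for $G_s$ obtained by keeping the terms with
$u_\ell(s)=0$. Conjugating so that $T_H\subset T$, we put
\begin{equation}\label{eq:Delta}
 \sigma(M)=(T_H,\Delta_M),\qquad
 \Delta_M=|T_oM|-|\fg|=|S|+|\fg^f|-2|\fh| .
\end{equation}

\begin{Definition}\label{def:adm}
A model is \emph{anomaly free} if $\Delta_M(\alpha^\vee)$ is even for each
coroot $\alpha^\vee$ of $H$. It is \emph{admissible} if it is hyperspherical
and anomaly free, and $H$ is connected.
\end{Definition}

Modulo $2$ the function $\Delta_M$ is linear, so the anomaly condition says
that it is even on the coroot lattice of $H$. Two lines exchanged by the
reflection in $\alpha$ contribute equally to $\Delta_M(\alpha^\vee)$. Hence
\begin{equation}\label{eq:parity}
 \Delta_M(\alpha^\vee)\equiv c_\ell\,u_\ell(\alpha^\vee)\pmod 2,
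 \qquad \ell=\mathbb Q\alpha .
\end{equation}

There are two trivial ways to make $G$ smaller. We can divide by a central
torus which acts trivially. And if $G'\supset H$ is a connected normal
subgroup such that $G/G'$ is a torus, the triple $(H,e,S)$ also defines a
$G'$-model $M'$. We then say that $M$ is \emph{induced} from $M'$. Neither
operation affects admissibility.

\subsection{Fixed components and local models}
We use two theorems of Luna \cite{Lu} on an affine $G$-variety $Y$ and a
torus $K\subset G$. The map $Y^K\ds Z_G(K)\to Y\ds G$ is finite. For
$y\in Y^K$, the orbit $Gy$ is closed if and only if $Z_G(K)y$ is closed.

Let $s\in\ft$. A \emph{fixed component} of $s$ is a component $F$ of the
fixed locus of the smallest torus whose Lie algebra contains $s$. It meets
$Go$, so we may assume $o\in F$. Then $F$ is the $G_s$-model attached to
$(H\cap G_s,e,S^s)$, and $\sigma(F)$ is the germ of $\sigma(M)$ at $s$.

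Next let $m\in M$ have a closed orbit, and let $a\in\ft^*$ be the
semisimple part of $\mu(m)$. The symplectic slice theorem
\cite{Lo1}, \cite[\S5]{Kn3} gives a $G_a$-model $M_a$, attached to a triple
$(H_a,e_a,S_a)$ with $H_a=G_m$, with the following property. Shift the
moment map of $M_a$ by $a$. Then saturated analytic neighborhoods of $Gm$
in $M$ and of the base orbit in $G\times^{G_a}M_a$ are isomorphic as
Hamiltonian $G$-manifolds. We call $M_a$ the \emph{local model} at $m$.

The group $H_a$ is conjugate into $H$, and $T_mM=\fg/\fg_a\oplus T_oM_a$.
Therefore $\Delta_{M_a}$ is the restriction of $\Delta_M$. Note also that
\begin{equation}\label{eq:vanish}
 a|_{\fh_a}=0 .
\end{equation}
Indeed, the moment map of a maximal torus of $H_a$ is constant on its fixed
component through $m$, and this constant is zero by homogeneity.

\subsection{The generic structure}
\begin{Lemma}\label{lem:generic}
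If $M$ is coisotropic and anomaly free, the general fiber of $q$ is a
single orbit. If $M$ is admissible, the local model at a general point is
$T^*(L/L_0)$, where $L=G_a$, and the generic stabilizer $L_0$ contains
$[L,L]$.
\end{Lemma}

\begin{proof}
Take the local model $G_a\times^{H_a}V_a$ over a general point of $M\ds G$.
Then $V_a=V_a^{H_a}\oplus V'$, where $V'$ is self-dual and has no
nonconstant invariants. Suppose $V'\ne0$. By Luna's theorem $V'$ has no
zero weight, and its weights on some line $\ell$ form a nonzero self-dual
representation without invariants of a reductive group of rank one. The
only such representation is $\CC^2$ for $\SL_2$. This gives $c_\ell=-1$ and
$u_\ell(\alpha^\vee)=\pm1$, which is an anomaly by \eqref{eq:parity}.

Thus $H_a=L_0$ acts trivially on $V_a$, and hence on $\fg_a/\fl_0$. If it is
connected, it is normal in $G_a$, and the moment map of $M_a$ dominates
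$\fl_0^\perp$. Since $a$ is general, $G_a/L_0$ is a torus. Finally $S_a=0$
because $M$ is coisotropic.
\end{proof}

Let $M$ be admissible. A \emph{sheet} of $M$ is an irreducible component
$\Sigma$ of $\mu^{-1}(\ft^*)$ such that $G\Sigma$ is dense. The sheets are
permuted transitively by $W$. Fix one, let $L\supset L_0$ be the groups
attached to its general point, and put $T_0=T\cap L_0$ and $A=T/T_0$. Then
$\mu(\Sigma)$ is dense in $\fa^*$, and $\dim M=\dim G/L+2\dim A$.

We use the following results of Losev on conical Hamiltonian varieties
\cite[\S1.2]{Lo2}. The map $M\ds G\to\fg^*\ds G$ is finite, $q$ is
equidimensional, and the general fiber of $\Sigma\to\fa^*$ is one
$A$-orbit. So
\[
 M\ds G=\fa^*/W_M ,
\]
where $W_M$ is the image in $\GL(\fa^*)$ of the stabilizer of $\Sigma$ in
$W$. For $a\in\fa^*$ we write $[a]$ for its class. From now on $M_a$ is the
local model at a point over $[a]$ whose moment has semisimple part $a$.

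\begin{Proposition}\label{prop:inherit}
The group $W_M$ is generated by reflections. All local models and all fixed
components of $M$ are admissible.
\end{Proposition}

\begin{proof}
As $H$ is connected, $M$ has no nontrivial connected equivariant \'etale
cover. The general fiber of $q$ is irreducible. By purity, a connected
finite normal cover of $M\ds G$ is therefore trivial if its normalized
pullback to $M$ is unramified in codimension one. Since $q$ is
equidimensional, this applies to $\fa^*/W'$, where $W'\subset W_M$ is
generated by the reflections. So $W'=W_M$, and $M\ds G$ is an affine space.

The generic stabilizer is connected and general orbits are closed. Hence
$\pi_0(H_a)$ acts faithfully on $V_a\ds H_a^\circ$. It fixes the origin, and
the quotient is smooth. If $\pi_0(H_a)\ne1$, the quotient map is thus
ramified along a divisor, with some index $k>1$. Then there is an
irreducible polynomial $p$ on $M\ds G$ such that the divisor of $p\circ q$
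is divisible by $k$. Adjoining $p^{1/k}$ contradicts the first paragraph.
So $H_a$ is connected. The other conditions for $M_a$ are clear.

A fixed component $F$ has connected $H\cap G_s$. It is coisotropic by
Luna's theorem and anomaly free by \eqref{eq:parity}. By
Lemma~\ref{lem:generic} and Luna's criterion, a general point of $F$ has a
closed $G$-orbit. Its stabilizer in $G_s$ is the centralizer of a torus in
the connected group $H_a$, hence is connected.
\end{proof}

We say that a model is of \emph{Levi type} if $H$ is connected, $e$ is
principal in the centralizer of $T_H$, and $S^{T_H}=0$. An admissible model
is of Levi type. Indeed its fixed component for generic $s\in\ft_H$ is
coisotropic, so that $\dim\fg_s^f+\dim S^{T_H}\le\rk G$.

\section{Degrees of covariants}\label{sec:deg}

In this section $M$ is admissible and $\Sigma$ is a sheet.

\subsection{Covariants on a sheet}
For $\lambda\in X^*(A)$ let $P_\lambda\supset L$ be the parabolic subgroup
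whose roots are the $\alpha$ with $\langle\lambda,\alpha^\vee\rangle\ge0$.
We regard $R_\lambda=\Hom_G(V_\lambda,\CC[M])$ as the space of
$P_\lambda$-eigenfunctions of weight $\lambda$. The algebra
$\bigoplus_{n\ge0}R_{n\lambda}$ is finitely generated, since it is the ring
of invariants of $M\times C_\lambda$, where
$C_\lambda=\Spec\bigoplus V_{n\lambda}^*$.

Let $I_\lambda$ be the graded $\CC[\fa^*]$-module generated by the
restrictions to $\Sigma$ of elements of $R_\lambda$. It is nonzero because
the general orbit $G/L_0$ is closed. It is torsion free of rank one, and
$I_\lambda I_{-\lambda}\subset\CC(\fa^*)$. We note two properties.
\begin{enumerate}
\item[(a)] Near $a\in\fa^*$ the sheet $\Sigma$ gives a sheet of $M_a$, with
the same torus $A$. The modules $I_\lambda$ for $M$ and for $M_a$ have the
same analytic stalk there. This follows from Frobenius reciprocity, as the
extremal vector of $V_\lambda$ generates an irreducible $G_a$-summand.
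\item[(b)] If $\lambda$ is a character of $G_a$ trivial on $H_a$, then $M_a$
has an invertible eigenfunction $z$ of weight $\lambda$, and
$R_{n\lambda}(M_a)=z^n\CC[M_a]^{G_a}$ for all $n\in\mathbb Z$.
\end{enumerate}

\begin{Proposition}\label{prop:free}
The module $I_{n\lambda}$ is free for sufficiently divisible $n$.
\end{Proposition}

\begin{proof}
Let $U$ be the unipotent radical of a parabolic subgroup of $P_\lambda$ with
Levi factor $L$. At a general point $m\in\Sigma$, the symplectic complement
of $T_m\Sigma$ is $\fg/\fl$, and $T_m(Um)$ is Lagrangian in it. So the
Poisson bracket of two $U$-invariant functions restricts to their bracket
on $\Sigma$. Therefore $\bigoplus_nI_{n\lambda}$ is a Poisson algebra.

For divisible $n$, the variety $Q=\Proj\bigoplus_kI_{k\lambda}$ is the
blowup of $I_{n\lambda}$. Let $Z\subset\fa^*$ be the closed conical set over
which $Q\to\fa^*$ is not an isomorphism. For $\phi\in I_{n\lambda}$ the
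derivation $\phi^{-1}\{\phi,\cdot\}$ preserves the coordinate ring of the
chart $\phi\ne0$. On $\CC(\fa^*)$ it is $\pm n$ times the constant vector
field $\partial_\lambda$. So $\partial_\lambda$ lifts to $Q$. Since $Q$ is
proper over $\fa^*$, its flow lifts too, and $Z$ is stable under translation
by $\lambda$. By \eqref{eq:vanish}, (a) and (b), we have $\lambda\notin Z$.
Hence $0\notin Z$, and $Z$ is empty.
\end{proof}

For divisible $n$ let $k_\pm$ be the degrees of generators of
$I_{\pm n\lambda}$. We define
\[
 d_M(\lambda)=\frac{k_++k_-}{2n},\qquad \gamma(M)=(A^\vee,d_M).
\]
Here $A^\vee\subset T^\vee$ is the subtorus with coweight lattice $X^*(A)$.
The function $d_M$ is $W_M$-invariant.

Let $\Pi\subset\fa$ be a rational subspace, and let $a$ be generic in
$\Pi^\perp$. By \eqref{eq:vanish} the lattice $X^*(A)\cap\Pi^\perp$ consists
of characters of $G_a$ which are trivial on $H_a$. Let $G_\Pi$ be their
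common kernel and $T_\Pi=T\cap G_\Pi$. Then $M_a$ is induced from an
admissible $G_\Pi$-model $M_\Pi$ of rank $\dim\Pi$. The coweight lattice of
its torus $T_\Pi/T_0$ is $X_*(A)\cap\Pi$. In particular every rational line
$\ell\subset\fa$ gives a model $M_\ell$ of rank one. Write
$d_{M_\ell}=c_\ell|u_\ell|$.

\begin{Proposition}\label{prop:walls}
We have $d_M=\sum_\ell c_\ell|u_\ell|$. Thus $\gamma(M)$ is a datum for
$G^\vee$, and $\gamma(M_a)$ is its germ at $a$.
\end{Proposition}

\begin{proof}
The generator of $I_{n\lambda}I_{-n\lambda}$ is a homogeneous rational
function on $\fa^*$, of degree $nd_M(\lambda)$ in the usual sense. A prime
divisor which is not a rational hyperplane contains generic points of
$\fa^*$, and there the generator is a unit by (a) and (b). Its order along
$\ell^\perp$ is $nc_\ell|u_\ell(\lambda)|$ by (a).
\end{proof}

\subsection{The restriction formula}
Let $F$ be a fixed component of $s\in\ft$, with a sheet $\Sigma'$ and torus
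$A'$. Take $m\in\Sigma'$ such that $a=\mu(m)$ is generic in $\fa'^*$.
Replacing $\Sigma$ by a $W$-conjugate, we can arrange that $a\in\fa^*$ and
$q(m)=[a]$. We then say that $\Sigma$ is \emph{adjacent} to $\Sigma'$. In
this case $\fa'^*\subset\fa^*$, and this inclusion induces the map
$F\ds G_s\to M\ds G$.

\begin{Proposition}\label{prop:restr}
If $\Sigma$ is adjacent to $\Sigma'$, then $d_F$ is the restriction of $d_M$
to $X^*(A')$.
\end{Proposition}

\begin{proof}
Let $\lambda\in X^*(A')$. It is a character of $G_a$, trivial on $H_a=G_m$
by \eqref{eq:vanish}. By (a) and (b), an element of $R_{n\lambda}$ is nonzero
at $m$ if and only if it generates $I_{n\lambda}$ at $a$. So by
Proposition~\ref{prop:free}, the number $k_+/n$ is the least slope
$\deg\phi/r$ of a homogeneous $\phi\in R_{r\lambda}$ with $\phi(m)\ne0$. The
same description holds for $F$.

Apply Luna's finiteness theorem to $M\times C_\lambda$. Since
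$\lambda(s)=0$, it shows that $\bigoplus_r R_{r\lambda}(F)$ is finite over
$\bigoplus_r R_{r\lambda}(M)$. Let $\psi\in R_{r\lambda}(F)$ be homogeneous
and nonzero at $m$. In a homogeneous integral equation for $\psi$, some
coefficient other than the leading one is nonzero at $m$, and it has the
same slope as $\psi$. So the least slopes for $F$ and $M$ agree. The same
applies to $-\lambda$.
\end{proof}

\section{Rank one}\label{sec:one}

\subsection{The list}
We first recall the irreducible symplectic representations $E$ which are
coisotropic \cite[Table~1]{Kn3}. For the highest weight $\lambda$ we record
$\delta=\dim E-\dim G/G_\lambda-2$. Besides the standard representation of
$\Symp_{2m}$, they are the following.
\begin{equation}\label{eq:knop}
\begin{array}{lll}
 \text{group}&E&\delta\\ \hline
 \Symp_{2m}\times\SO_p\ (p\ge3)&\CC^{2m}\otimes\CC^p&(2m-2)(p-2)\\
 \Symp_{2m}\times\Spin_7&\CC^{2m}\otimes\CC^8&12(m-1)\\
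 \Symp_{2m}\times G_2\ (m\le2)&\CC^{2m}\otimes\CC^7&10(m-1)\\
 \SL_2\times\Spin_9,\ \Spin_{13}&\CC^2\otimes\CC^{16},\ \CC^{64}&8,\ 20\\
 \SL_2,\ \Symp_6,\ \SL_6&
 \operatorname{Sym}^3\CC^2,\ \Lambda^3_0\CC^6,\ \Lambda^3\CC^6&0\\
 \Spin_{11},\ \Spin_{12},\ E_7&\CC^{32},\ \CC^{32},\ \CC^{56}&0
\end{array}
\end{equation}
In all of them, a weight which is not extremal is half of a root.

\begin{Proposition}\label{prop:list}
Up to normal subgroups acting trivially and isogenies, an admissible model
of rank one has one of the following types.
\begin{enumerate}
\item[$\ty0$:] $T^*\CC^\times$.
\item[$\ty T$:] $T^*\CC$.
\item[$\ty U$:] $T^*\CC^n$, $n\ge2$, for $\SL_n$ or $\Symp_n$, possibly with
scalars.
\item[$\ty W$:] $G\times(e+\fg^f)$ for $G=\SL_2$ or $\PGL_2$, with $e\ne0$.
\item[$\ty O$:] $T^*(\SO_{2n}/\SO_{2n-1})$, $n\ge2$, or $T^*(\Spin_7/G_2)$.
\item[$\ty E_2$:] $T^*S^2$.
\item[$\ty E_1$:] $T^*(\SO_{2n+1}/\SO_{2n})$, $n\ge2$, or $T^*(G_2/\SL_3)$.
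\item[$\ty E_0$:] the cotangent bundle of $\SL_{n+1}/\GL_n$ or
$\Symp_{2n+2}/(\Symp_2\times\Symp_{2n})$, $n\ge2$, or of $F_4/\Spin_9$.
\item[$\ty F$:] $\CC^2\otimes\CC^{2n}$ $(n\ge2)$, $\CC^2\otimes\CC^8$,
$\Lambda^3\CC^6$, either $\CC^{32}$, or $\CC^{56}$, from \eqref{eq:knop}.
\end{enumerate}
\end{Proposition}

\begin{proof}
A summand of $V$ which has a nonconstant invariant maps onto the curve
$V\ds H$. By Lemma~\ref{lem:generic} it is all of $V$. If $e\ne0$, this
applies to $\CC f$, so $\fg=\fh\oplus\fsl_2$ and we get $\ty W$. If $e=0$ and
$H\ne G$, it applies to $\fg/\fh$. Then $M=T^*(G/H)$ with $G/H$ affine of
rank one, and \cite{Ak} gives $\ty0$, $\ty O$ and $\ty E_j$.

If $H=G$, then $S$ is either $T^*E$ with $E$ irreducible, or is irreducible.
Here $L=G_\lambda$ for the highest weight $\lambda$, so
$\dim S=\dim G/G_\lambda+2$. In the first case $G$ is transitive on
$\mathbb P(E)$, which gives $\ty T$ and $\ty U$. In the second case
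$\delta=0$. The representations $\CC^2\otimes\CC^p$ with $p$ odd, including
the one for $G_2$, and $\Lambda_0^3\CC^6$ are anomalous. The generic
stabilizer of $\operatorname{Sym}^3\CC^2$ has order $3$. This leaves $\ty F$.
\end{proof}

The invariants are generated in degree $2$ in types $\ty0,\ty T,\ty U$, so
there $W_M=1$. In the other types the degree is $4$ and $W_M=\{\pm1\}$.

\subsection{The dual side}\label{subsec:table}
For any admissible $M$, the centralizer of $A^\vee$ in $G^\vee$ is
$L^\vee$. Fix a principal $\fsl_2$-triple $(e^\dagger,h^\dagger,f^\dagger)$
in $\fl^\vee$, and let $\fz\subset\fg^\vee$ be its centralizer. It is
reductive, and the center of $\fl^\vee$ is a Cartan subalgebra.

Let $M$ have rank one, and let $u$ generate $X_*(A)=X^*(A^\vee)$. The
following table gives $d_M$ and the positive weights of $A^\vee$ on the
centralizer of $f^\dagger$. The last two columns define a \emph{root}
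$\beta$ and a multiset $\Theta$.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c}
 \text{type}&d_M&\text{weights}&\beta&\Theta\\ \hline
 \ty0&0&\text{none}&\text{none}&\emptyset\\
 \ty T&|u|&\text{none}&\text{none}&\pm u\\
 \ty U&|u|&u&\text{none}&\emptyset\\
 \ty W&-|\beta|&\beta&u\text{ or }2u&\emptyset\\
 \ty O&0&\beta,\beta&u\text{ or }2u&\emptyset\\
 \ty E_j&0&\beta,\text{ and }u\ (2-j\text{ times})&2u&\pm u\ (j\text{ times})\\
 \ty F&|u|&\beta,\beta,\beta&u&\emptyset
\end{array}
\end{equation}
In every row
\begin{equation}\label{eq:row}
 d_M=|\Theta|+|(\fg^\vee)^{f^\dagger}|-2|\beta| ,
\end{equation}
where the last term is omitted if there is no root.

Let us check $d_M$. In types $\ty T,\ty U,\ty F$ the sheet is spanned by two
extremal vectors of weights $\pm\lambda$. The weight $\lambda$ generates
$X^*(A)$, and $I_{\pm n\lambda}$ is generated by the $n$-th power of a linear
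coordinate. For $T^*(G/H)$ all degrees are nonnegative. A highest weight
function $\phi$ on $G/H$ has degree $0$, and it is nonzero on the sheet,
which meets the graph of $d\log\phi$. In type $\ty W$ for $\SL_2$ we have
$M=\{(v,x)\in\CC^2\times\fsl_2\mid\det(v,xv)=1\}$, and the generators are
powers of the coordinates of $v$, which have degree $-1$.

To check the weights, we list the dimensions of the irreducible summands of
the weight spaces of $\fg^\vee$ under the triple. In type $\ty U$ there is one
summand, of dimension $n-1$. In types $\ty E_j$ the weight $2u$ has
dimension one. The weight $u$ has summands $(2n-2)$ or $(4)$ for $\ty E_1$,
and $(n-1,n-1)$, $(2n,2n-2)$ or $(10,4)$ for $\ty E_0$. In types
$\ty W,\ty O,\ty F$ there is just one positive weight $\beta$, and the
factors of $\fg^\vee$ contribute as follows:
\begin{gather*}
 \fsl_2\colon(1),\qquad \fso_{2n}\colon(2n-3,1),\qquad \fsp_6\colon(5,1),\\
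 \fsl_6\colon(5,3,1),\qquad \fsp_{10},\fso_{12}\colon(9,5,1),\qquad
 \mathfrak e_7\colon(17,9,1).
\end{gather*}
So in these three types each simple factor involved meets $\fz$ in a copy of
$\fsl_2$. In all types with a root, we conclude that the weight space
$\fz_\beta$ is a sum of at most three root spaces of commuting copies of
$\fsl_2$ in $\fz$. The sum $\beta^\vee$ of their coroots lies in $X^*(A)$. A
vector in $\fz_\beta$ belongs to an $\fsl_2$-triple with neutral element
$\beta^\vee$ exactly when all its components are nonzero.

\begin{Lemma}\label{lem:unique1}
Let $M$ have rank one, and let $N$ be a $G^\vee$-model of Levi type with
$\sigma(N)=\gamma(M)$. Then its group has roots $\pm\beta$, or none, and its
symplectic representation has weights $\Theta$, as in \eqref{eq:table}.
\end{Lemma}

\begin{proof}
Let $bu$ be the positive root, with $b=0$ if there is none. Let $tu$ be the
sum of the positive weights of the representation. By \eqref{eq:Delta} and
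\eqref{eq:row}, the number $2b-t$ has the same value as in the table. A root
must be one of the listed weights. If $b=1$ then $t=0$, since there is no
zero weight. In each row these conditions determine $b$ and $t$. Finally
$t\le1$ if $b=0$, while for $b=2$ we have $t\le2$ and all weights are odd.
\end{proof}

\subsection{Edges}
Let $M$ be admissible of any rank. The \emph{type} of a line
$\ell\subset\fa$ is the type of $M_\ell$. We call $\ell$ an \emph{edge} if
$M_\ell$ is full, that is, of type $\ty T$, $\ty U$, $\ty E_j$ or $\ty F$. For
an edge and generic $a\in\ell^\perp$, choose the base point of $M_a$ to be
fixed by $T_\ell$. Let $F_\ell$ be the fixed component of $T_\ell$ in $M$
through this point. It has a sheet over $\ell^\perp$ to which $\Sigma$ is
adjacent.

\begin{Corollary}\label{cor:edge}
\textup{(a)} We have $c_\ell\le1$. If $c_\ell=1$ then $\ell$ is an edge, and if
$c_\ell<0$ then $\ell$ has type $\ty W$. For an edge, $d_{F_\ell}$ is the
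restriction of $d_M$ to $\ell^\perp$.

\textup{(b)} If all $c_\ell\ge0$, the vectors $u_\ell$ with $c_\ell=1$ are part
of a basis of $X_*(A)$.

\textup{(c)} Let $M$ have rank two. For an edge $\ell$ let $\lambda_\ell$
generate $X^*(A)\cap\ell^\perp$. Then $d_M(\lambda_\ell)\le1$. The model $M$ is
full if $d_M(\lambda_\ell)=1$, and also if $d_M(\lambda_\ell)=0$ and
$\lambda_\ell$ is proportional to a root of $G$.

\textup{(d)} Let $M$ be full of rank two. Every weight of $T$ on $T_oM$ lies on
a $W$-conjugate of one of the lines $\mathbb Q\lambda_\ell$. Such a line
contributes at most $4$ to $\dim M$ if it contains a root, and at most $2$
otherwise.
\end{Corollary}

\begin{proof}
Part (a) follows from \eqref{eq:table} and Proposition~\ref{prop:restr}. In
(b), restrict to $\ell^\perp$ for one line with $c_\ell=1$. By (a) for
$F_\ell$, the other vectors remain primitive and on distinct lines. Now use
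induction.

For a group of rank one, the admissible models are the point,
$T^*\CC^\times$, type $\ty W$, and the three full models $T^*\CC$, $T^*\CC^2$,
$T^*S^2$. In (c) this applies to $F_\ell$, after dividing by $T_\ell$. In (d)
it applies to the fixed component of the connected kernel of a weight. The
local model at a general point of that component is induced from a full
model of rank one, so it comes from an edge.
\end{proof}

\section{Construction of the dual}\label{sec:dual}

Let $M$ be admissible. Let $\Phi\subset X_*(A)$ consist of the roots
$\pm\beta$ of all the models $M_\ell$, and let $\Theta$ be the union of their
multisets. Both are $W_M$-invariant. By Proposition~\ref{prop:inherit},
$\Phi$ is a reduced root system with coroots $\beta^\vee\in X^*(A)$ and Weyl
group $W_M$. In this section we show that $\Phi$ and $\Theta$ come from a
subgroup of $G^\vee$ and a symplectic representation of it. To study the
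lines in a subspace $\Pi$ we may always replace $M$ by $M_\Pi$.

\subsection{The subgroup}
\begin{Lemma}\label{lem:closed}
If $\beta\ne\beta'$ are simple roots of $\Phi$, then $\beta-\beta'$ is not a
weight of $A^\vee$ on $\fz$.
\end{Lemma}

\begin{proof}
Suppose that it is. We may assume that $M$ has rank two. The line $\ell$
through $\beta-\beta'$ contains no root, so it has type $\ty U$ with $n=2$, and
$u_\ell=\beta-\beta'$. Put $\lambda=\lambda_\ell$ and
$k=\beta(\lambda)=\beta'(\lambda)>0$. If $\Phi$ is $A_2$, $B_2$ or $G_2$, the
lines in $W_M\ell$ contribute $6k$, $12k$ or $30k$ to $d_M(\lambda)$. The root
lines contribute at least $-4k$, $-7k$ or $-16k$. This contradicts
$d_M(\lambda)\le1$.

So $\Phi=A_1\times A_1$. The line through $\beta+\beta'$ contributes $2k$, and
each root line at least $-k$. Any further $W_M$-orbit of lines would add at
least $2$, so there is none. We may therefore assume that $\beta$ has type
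$\ty W$. Either $\beta'$ has type $\ty W$ and $d_M(\lambda)=0$, or it has type
$\ty O$ and $d_M(\lambda)=k=1$.

The weights $\beta$ and $\beta'\pm\beta$ have multiplicity one in $\fg^\vee$.
Their root vectors, with the opposite ones, generate a copy of $\fso_5$
commuting with $[\fl^\vee,\fl^\vee]$. It contains a vector of weight $\beta'$.
In type $\ty O$ such an invariant vector exists only for $S^3$. Hence, up to
isogeny and factors acting trivially, we are in one of two cases:
\begin{align*}
 &G=\Symp_4,&&\lambda\in\mathbb Q(\epsilon_1+\epsilon_2),&&\dim M=12;\\
 &G=\Symp_4\times\Symp_2,&&
 \lambda\in\mathbb Q(\epsilon_1+\epsilon_2+\epsilon_3),&&\dim M=14.
\end{align*}
In both, $M$ is full by Corollary~\ref{cor:edge}(c). The only edges are the
lines through $\beta\pm\beta'$. So Corollary~\ref{cor:edge}(d) gives
$\dim M\le8$, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:group}
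There is a connected reductive subgroup $H^\dagger\subset G^\vee$ with maximal
torus $A^\vee$, root system $\Phi$, and Lie algebra in $\fz$. It is unique up
to conjugation by the center of $L^\vee$.
\end{Proposition}

\begin{proof}
For each simple root $\beta_i$ choose a triple $(e_i,\beta_i^\vee,f_i)$ in
$\fz$ as in \S\ref{subsec:table}. By Lemma~\ref{lem:closed} we have
$[e_i,f_j]=0$ for $i\ne j$. The Serre relations follow, since $\fz$ is finite
dimensional. This proves existence.

Consider the roots of $\fz$ which restrict to simple roots of $\Phi$. They lie
in an open half space, and no difference of two of them is a root. So they are
linearly independent, and the center of $L^\vee$ is transitive on the choices
of $(e_i)$.
\end{proof}

\subsection{The representation}
A \emph{weight of type $\ty T$} is a primitive vector on a line of type
$\ty T$. These occur once in $\Theta$. The other elements of $\Theta$ are
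halves of roots.

\begin{Lemma}\label{lem:plane}
Let $\Pi$ be a plane spanned by a weight $\theta$ of type $\ty T$ and a root.
Then one of the following holds.
\begin{enumerate}
\item[(i)] $\Phi\cap\Pi$ is $A_1$ or $A_2$, and
$|\langle\theta,\alpha^\vee\rangle|\le1$ for all $\alpha\in\Phi\cap\Pi$.
\item[(ii)] $\Phi\cap\Pi=\{\pm\beta,\pm2\chi\}$ and $\theta=\chi+\beta$, where
$\chi\in\Theta$ lies on a line of type $\ty E_1$ or $\ty E_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that $M$ has rank two. Let $\ell=\mathbb Q\theta$,
$\lambda=\lambda_\ell$ and $m_\alpha=|\langle\theta,\alpha^\vee\rangle|$. The
line through $s_\alpha\theta$ contributes $m_\alpha|\alpha(\lambda)|$ to
$d_M(\lambda)$. The line through $\alpha$ contributes at least
$-|\alpha(\lambda)|$, and $\alpha(\lambda)\ne0$.

Suppose that $\Phi=\{\pm\alpha\}$ and $m_\alpha\ge2$. Then $d_M(\lambda)\le1$
forces $\alpha$ to have type $\ty W$ and $d_M(\lambda)=1$, and there are no lines
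of nonzero type besides these three. So $M$ is full and $\dim M=6$. But
$W\lambda$ spans two lines, which contain no root. This contradicts
Corollary~\ref{cor:edge}(d).

Suppose that $\Phi=A_2$. The lines through $s_\alpha\theta$ with $\alpha>0$ and
$m_\alpha\ne0$ are distinct. If $\theta$ is regular, the numbers $m_\alpha$ are
$p,p',p+p'$ with $p\ne p'$, and $d_M(\lambda)\ge\sum(m_\alpha-1)\ge3$. So
$\theta=p\omega$ for a minuscule weight $\omega$. Then
$d_M(\lambda)\ge(2p-4)k$, where $k=\min|\alpha(\lambda)|$, and so $p\le2$. If
$p=2$, the lattice contains $\omega=3\omega-\theta$, and $\theta$ is not
primitive. Thus (i) holds.

In the remaining cases $-1\in W_M$. Lift it to $w\in W$ stabilizing $\Sigma$.
Let $m\in F_\ell$ be the base point of $M_\lambda$. As $\ell$ has type $\ty T$, we
have $G_\lambda=L$ and $G_m\supset[L,L]$. The representation $S_\lambda$ has
weights $\pm\eta$, where $\eta$ generates $X^*(T_\ell/T_0)$. So $w$ preserves
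$T_\ell$, and
\begin{equation}\label{eq:eta}
 w\eta=-\eta .
\end{equation}
The points of $Gm$ with moment $-\lambda$ form one $T$-orbit. It contains $wm$,
and it meets $F_\ell$ because $[-\lambda]=[\lambda]$. Hence $wF_\ell=F_\ell$.
Choose the base point $o$ in $F_\ell$.

Assume that $M$ is not full. Then $T_H=T_\ell$, and $w$ acts on $T_H$ as an
element of the Weyl group $W_H$. We have $\Delta_M=|\eta|-|\fl|$, so
$\mathbb Q\eta$ is the only line with a positive coefficient. It is preserved
by $W_H$, so by \eqref{eq:eta} it contains a root of $H$. This root is not
$2\eta$, by \eqref{eq:parity}. If it is $\eta$, the equality
$\Delta_M=|V|-|\fh|$ shows that $V$ contains two adjoint representations of the
corresponding $\PGL_2$. But $\dim V^{T_H}=\rk G-\rk H=1$. Therefore $M$ is full.

Next, $\lambda$ is not proportional to a root of $G$. Indeed $\fa^*$ is a plane
in the center of $\fg_\lambda$ on which $w=-1$. For a root, the center of the
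centralizer in $[\fg,\fg]$ contains a plane only in type $A_n$, $n\ge2$, and
then $W$ does not act on that plane by $-1$.

It follows that $F_\ell=T^*\CC$. So $w$ fixes $o$, and $\pm\lambda$ are weights of
$S$ of multiplicity one. They are exchanged by $w\in W_H$, hence lie in one
irreducible symplectic summand $E$, which contains $m$. Also $L\subset H$. Put
$E'=E/(\fh m+\CC m)$. As $T_\ell$-modules,
\[
 \fh m+\CC m\cong\fh/\fl\oplus\CC^2,\qquad
 (\fg/\fh)^{\oplus2}\oplus S\cong T_mM\cong\fg/\fl\oplus\CC^2\oplus S_\lambda ,
\]
with trivial action on $\CC^2$. So $\fg/\fh\oplus E'\oplus S/E$ has weights
$\pm\eta$. The three summands have even dimension, so only one is nonzero.

If it is $\fg/\fh$, its two weights are fixed by $W_H$, contrary to
\eqref{eq:eta}. Thus $H=G$, and $E$ occurs in \eqref{eq:knop} with $\lambda$
extremal and $\delta=\dim E'$. The only entry with $\delta=2$ is
$\CC^4\otimes\CC^3$, which is anomalous. So $\delta=0$ and $\dim S/E=2$. By
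\eqref{eq:eta}, $S/E$ is the standard representation of a factor $\SL_2$. Then
$E$ must be anomalous for this factor, and we obtain
\[
 M=\CC^2\otimes(\CC^{2n+1}\oplus\CC)
\]
for $\SL_2\times\SO_{2n+1}$, or for $\SL_2\times G_2$ with $n=3$.

Let $\omega,\epsilon$ be the highest weights of $\CC^2$ and $\CC^{2n+1}$, with
$\lambda=\omega+\epsilon$. They form a basis of $X^*(A)$. In the dual basis
$\theta=\pm(\omega^*-\epsilon^*)$. The weights of $A^\vee$ on $\fg^\vee$ lie on
the two coordinate lines, so these are the root lines. By \eqref{eq:table},
$\mathbb Q\omega^*$ has type $\ty W$ and root $\omega^*$. The line
$\mathbb Q\epsilon^*$ is an edge by Corollary~\ref{cor:edge}(d), since $\omega$
is a weight of $M$. It carries at most two of the positive weights counted in
\eqref{eq:table}, so it has type $\ty E_1$ or $\ty E_2$. This is (ii).
\end{proof}

\begin{Proposition}\label{prop:rep}
The multiset $\Theta$ is the character of a symplectic representation
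$S^\dagger$ of $H^\dagger$.
\end{Proposition}

\begin{proof}
A character $\chi$ which is half of a root is a weight of the standard
representation of a direct factor $\Symp_{2n}$ of $H^\dagger$. So $W_M\chi$ is
the character of a symplectic representation. We consider the orbits of
weights $\theta$ of type $\ty T$.

\emph{Minuscule orbits.} Here $V_\theta$ has character $W_M\theta$. If it is not
self-dual, we pair it with $V_{-\theta}$. Suppose it is self-dual. The longest
element of $W_M$ is a product of reflections in orthogonal roots. Hence
$2\theta=\beta_1+\dots+\beta_k$ with orthogonal roots $\beta_i$, and we take $k$
minimal. We have $k\ne1$, and $k\ne2$ by Lemma~\ref{lem:plane}. If $k=3$, the
invariant form on $V_\theta$ is nondegenerate on the $\SL_2^3$-submodule
$(\CC^2)^{\otimes3}$ generated by the extremal vector. So it is symplectic.

Suppose $k\ge4$, and pass to the span of the $\beta_i$. A coroot has the form
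$\sum a_i\beta_i^\vee$ with $2a_i\in\mathbb Z$, and $\sum|a_i|\le1$ because
$\theta$ is minuscule. A coroot $\frac12(\beta_i^\vee\pm\beta_j^\vee)$ would give
a subsystem $B_2$ in which $\beta_i+\beta_j$ is a root, contrary to the
minimality of $k$. So $\Phi=\{\pm\beta_i\}$.

Now restrict $d_M$ to $\theta^\perp$. A negative term $-|\beta_i|$ is cancelled by
$|\theta-\beta_i|$, so all coefficients are nonnegative. The weights
$\theta-\beta_i-\beta_j$ give the terms $|\beta_1+\beta_2|$, $|\beta_1+\beta_3|$ and
$|\beta_2+\beta_3|$. These three vectors are independent modulo $\theta$, and
their sum is divisible by $2$. This contradicts
Corollary~\ref{cor:edge}(a),(b) for $F_{\mathbb Q\theta}$.

\emph{Other orbits.} By Lemma~\ref{lem:plane} we have $\theta=\chi+\beta$, where
$\chi\in\Theta$ is the weight $\epsilon_1$ of a factor $\Symp_{2n}$, the root
$\beta$ is orthogonal to $\chi$, and $\beta\ne\pm2\epsilon_j$. If $\beta$ is a root
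of this factor, then $V_\theta=\Lambda^3_0\CC^{2n}$. Otherwise
$V_\theta=\CC^{2n}\otimes V_\beta$. In that case no root $\alpha$ of the factor of
$\beta$ is shorter than $\beta$. For if there were one, we could choose it with
$\langle\theta,\alpha^\vee\rangle\ge2$, and $\theta-\alpha$ is not half of a root,
contrary to Lemma~\ref{lem:plane}.

In both cases $V_\theta$ is symplectic, and its weights are $W_M\theta$ and
$W_M\chi$. Let $\Phi_\chi$ be the system of roots orthogonal to $\chi$. The
multiplicity of $\chi$ in $V_\theta$ is the number of simple roots of $\Phi_\chi$
which are conjugate to $\beta$. Since $\chi\in\Theta$, it suffices to show that at
most one simple root $\beta$ of $\Phi_\chi$ has $\chi+\beta$ of type $\ty T$.

Suppose $\beta_1$ and $\beta_2$ are two such roots. They span a subsystem $\Psi$ of
type $A_1\times A_1$ or $A_2$. Pass to the span of $\chi,\beta_1,\beta_2$, where
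$\Phi=\Psi\cup\{\pm2\chi\}$. Coefficient by coefficient,
\[
 d_M\ge\sum_{\alpha\in\Psi^+}\bigl(|\chi+\alpha|+|\chi-\alpha|-|\alpha|\bigr).
\]
Restrict to $(\chi+\beta_1)^\perp$. The line through $\beta_1-\beta_2$ now has a
positive coefficient, so we may restrict again to $(\beta_1-\beta_2)^\perp$. The
result is at least $2|\beta_1|$, contrary to Corollary~\ref{cor:edge}(a).
\end{proof}

\begin{Theorem}\label{thm:exist}
For every admissible $M$ there is a $G^\vee$-model $M^\vee$ of Levi type with
$\sigma(M^\vee)=\gamma(M)$, unique up to isomorphism. It is anomaly free.
\end{Theorem}

\begin{proof}
Take the model attached to $(H^\dagger,e^\dagger,S^\dagger)$. It has the required
datum by Proposition~\ref{prop:walls} and \eqref{eq:row}. It is anomaly free by
\eqref{eq:parity} and \eqref{eq:table}. Any other such model has the same roots
and weights, by Lemma~\ref{lem:unique1} applied to each line. Now use
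Proposition~\ref{prop:group}.
\end{proof}

\section{Reciprocity}\label{sec:rec}

\subsection{The main theorem}
Let $M$ be admissible and $N=M^\vee$. We have identifications
\[
 \fc:=M\ds G=\fa^*/W_M=\fh^\dagger\ds H^\dagger .
\]
If the vector field of $b\in\ft^*=\operatorname{Lie}T^\vee$ vanishes at
$n=[g,y]\in N$, let $\kappa(b,n)\in\fc$ be the class of
$\operatorname{Ad}(g^{-1})b\in\fh^\dagger$. A point
$x=(b,\xi)\in\ft^*\times_{\ft^*/W}\fc$ then determines two things. One is the
local model $M_x$ of $M$ over $\xi$, for the group $G_b$. The other is the fixed
component $N^x$ of $b$ on which $\kappa(b,\cdot)=\xi$. We have
\begin{equation}\label{eq:locfix}
 N^x\cong(M_x)^\vee .
\end{equation}
Indeed, after conjugating by $W$ we have $b\in\fa^*$ and $\xi=[b]$. Then
$\sigma(N^x)$ and $\gamma(M_x)$ are both the germ of $\gamma(M)$ at $b$, and
Theorem~\ref{thm:exist} applies.

\begin{Theorem}\label{thm:main}
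If $M$ is admissible, then $M^\vee$ is admissible and
$\gamma(M^\vee)=\sigma(M)$. Consequently $M^{\vee\vee}\cong M$, and
$M\mapsto M^\vee$ is a bijection between the isomorphism classes of admissible
hyperspherical varieties for $G$ and for $G^\vee$.
\end{Theorem}

The second sentence follows from the first by Theorem~\ref{thm:exist}. We prove
the first, together with Proposition~\ref{prop:match} below, by induction on
$\dim G$. For $\rk G\le1$ both are read off from \eqref{eq:table}. The point is
exchanged with $T^*\CC^\times$ or with type $\ty W$, the variety $T^*\CC$ is
self-dual, and $T^*\CC^2$ is exchanged with $T^*S^2$. So we assume $\rk G\ge2$.

By construction the duality exchanges induction with division by a central
torus acting trivially. Hence the induction hypothesis applies to $M_x$ if
$b\ne0$, and to fixed components of any $s\ne0$.

\subsection{Admissibility of the dual}
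\begin{Lemma}\label{lem:adm}
The model $N$ is admissible, and its rank is $\rk H$.
\end{Lemma}

\begin{proof}
Suppose first that $T_0=1$ and there are no edges. Then every root of $G^\vee$
has type $\ty W$, so $N$ is a point. If $H\ne1$, there is $x$ with $b\ne0$ for which
the stabilizer in $M_x$ has positive rank. Namely, take a general point in a
fixed component of $T_H$ if $M$ is not full, and of the connected kernel of a
weight of $T_oM$ if $M$ is full. By induction $N^x$ has positive rank, which is
absurd. So $H=1$.

Otherwise put $T'=T_0$ if $T_0\ne1$. If $T_0=1$, put $T'=T_\ell$ for an edge $\ell$,
chosen of type $\ty T$ or $\ty U$ if possible. Let $A'=T/T'$, and take generic
$a\in\fa'^*$ and $s\in\ft'$. Let $m$ be a $T'$-fixed base point of $M_a$. Let $F$ be
the fixed component of $s$ through $m$, and $\Sigma'$ its sheet through $m$.

The model $M_a$ is induced from a point or from a model for a group of rank
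one, so its dual is known explicitly. By \eqref{eq:locfix}, the fixed component
of $A'^\vee$ through the base point of $N$ contains a point $n$ with closed
orbit and moment $s$, at which this component has the local model
$T^*(T^\vee/A'^\vee)$. The orbit $G^\vee n$ is closed. Let $K$ be the stabilizer of
$n$, and $N_s$ the local model of $N$ at $n$. Then $Z_K(A'^\vee)=A'^\vee$ and
$Z_{G_s^\vee}(A'^\vee)=T^\vee$.

Replacing $K$ by $K^\circ$ in the triple of $N_s$ gives a model of Levi type. Its
datum is the restriction of $\Delta_N=d_M$ to $A'^\vee$, which is $\gamma(F)$ by
Proposition~\ref{prop:restr}. So this model is $F^\vee$. By induction it is
admissible of rank $\rk H$. Hence $N$ is coisotropic of rank $\rk H$, and its
generic stabilizer is connected if $K$ is.

If $T_0=1$ and all edges have type $\ty E_2$, we argue directly. In this case
$H^\dagger=G^\vee$, and $N$ is the sum of two copies of the standard
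representation of each of some factors $\Symp_{2n}$. Its generic stabilizer is
connected.

In all other cases $H_a\supset[G_a,G_a]$. Each component of $K$ contains an element
$g$ normalizing $A'^\vee$. It also normalizes $T^\vee$, and gives an element $w$ of
the Weyl group of $G_s$. We have $[wa]=\kappa(wa,n)=\kappa(a,n)=[a]$. So $wm$ has
moment $wa$ and lies in the closed orbit over $[wa]$. Since $H_a\supset[G_a,G_a]$,
such points form a single $T$-orbit, which lies in $\Sigma'$. Thus $w$ stabilizes
$\Sigma'$, and acts on $A'^\vee$ as an element of $W_F$. This is the Weyl group of
$K^\circ$. Therefore $g\in K^\circ Z_K(A'^\vee)=K^\circ$.
\end{proof}

If $M$ is not full, the theorem follows. Take a general point of a sheet of the
fixed component of $T_H$ through $o$. It gives $x$ with $b\ne0$ and
$\sigma(M_x)=(T_H,\Delta_M)$. By induction this datum is $\gamma(N^x)$. By
Proposition~\ref{prop:restr} it is the restriction of $\gamma(N)$ to a subtorus.
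By Lemma~\ref{lem:adm} the two tori have the same dimension.

\subsection{The full case}
Now let $M$ be full. Then $N$ has rank $\rk G$. By Lemma~\ref{lem:adm} for $N$, the
$G$-model $M'=N^\vee$ is admissible. It is full, and we denote its triple by
$(H',0,S')$.

A \emph{vertex} is a point $v\in M^T$. Put $\Delta_v=|T_vM|-|\fg|$. For primitive
$\theta\in X^*(T)$, the fixed component $C$ of $\ker\theta$ through $v$ is a point,
$T^*\CC$, $T^*\CC^2$ or $T^*S^2$. If it is not a point and $m\in C$ has moment
$\theta$, we call $(\theta,C,q(m))$ an \emph{arrow} at $v$. Here $C$ is taken up to
isomorphism. The arrow is a \emph{leg} if $C\ne T^*S^2$. Legs correspond to weights
of $S$, and the other arrows to roots of $G$ outside $H$.

For a sheet $v'$ of $N$, write $d_{v'}$ for the function $d_N$ on $X_*(T)$. The
rank one model of $N$ on the line $\mathbb Q\theta$ is $C^\vee$, for one of the same
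four varieties $C$. Suppose that $C$ is not a point. Take generic
$s\in\theta^\perp$, and a point $n$ fixed by $\theta$, with moment $s$, in the closed
orbit over $[s]$. We call $(\theta,C,\kappa(\theta,n))$ an \emph{arrow} at $v'$.

On both sides, $w\in W$ sends an arrow $(\theta,C,\xi)$ to an arrow
$(w\theta,C,\xi)$ at the translated vertex or sheet. One arrow determines all
arrows on its line at the same vertex or sheet. They are $(\pm\theta,C,\pm\xi)$,
with equal signs if $C=T^*\CC$ and with arbitrary signs otherwise. We say that
$v$ and $v'$ \emph{match} if they have the same arrows. This implies
$\Delta_v=d_{v'}$. So the following statement completes the proof of
Theorem~\ref{thm:main}.

\begin{Proposition}\label{prop:match}
Every vertex of $M$ matches a sheet of $N$.
\end{Proposition}

\begin{Lemma}\label{lem:arrows}
The arrows at all vertices of $M$ and the arrows at all sheets of $N$ form the
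same set. In an arrow, $C$ is determined by $(\theta,\xi)$.
\end{Lemma}

\begin{proof}
The pair $x=(\theta,\xi)$ occurs for $M$ if and only if the stabilizer in $M_x$ has
rank $\rk G-1$. It occurs for $N$ if and only if $N^x$ has rank $\rk G-1$. These are
equivalent by \eqref{eq:locfix} and induction. Regard $d_M=\Delta_N$ as a function
on the integral points of $\fc$. For an arrow of $M$ we have
$d_C(\theta)=d_M(\xi)$ by Proposition~\ref{prop:restr}. For an arrow of $N$ we have
$d_C(\theta)=\Delta_{C^\vee}(\theta)=\Delta_N(\xi)$. This number and the centralizer
of $\ker\theta$ determine $C$.
\end{proof}

\begin{Lemma}\label{lem:nolegs}
Proposition~\textup{\ref{prop:match}} holds if there are no legs.
\end{Lemma}

\begin{proof}
Here $M=T^*(G/H)$ and $M'=T^*(G/H')$. Take an arrow $x=(\theta,\xi)$, and a sheet
$v'$ of $N$ adjacent to a sheet of $N^x$. Both $M_x$ and a local model of $M'$ have
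the datum $\gamma(N^x)$, which is the restriction of $d_{v'}$ to $\theta^\perp$. They
are isomorphic by Theorem~\ref{thm:exist}. So $M$ and $M'$ have conjugate generic
stabilizers.

Both varieties are products over the simple factors of the adjoint group, so
we consider one factor. By \cite{Kr}, a proper connected reductive spherical
subgroup of full rank is symmetric, or is $\GL_n\subset\SO_{2n+1}$,
$C_{n-1}T_1\subset C_n$ or $A_2\subset G_2$. Here $T_1$ is a torus of rank one. For a
symmetric subgroup, the generic stabilizer is the centralizer of a Cartan
subspace, whose component group is classical. Its connectedness leaves only
\begin{gather*}
 A_{p-1}A_{n-p}T_1\subset A_n;\qquad D_n,\ A_{n-1}T_1\subset B_n;\qquad
 C_pC_{n-p},\ C_{n-1}T_1\subset C_n;\\
 A_{n-1}T_1,\ D_{n-1}T_1\subset D_n;\quad D_5T_1\subset E_6;\quad
 E_6T_1\subset E_7;\quad B_4\subset F_4;\quad A_2\subset G_2 .
\end{gather*}
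The generic stabilizer determines $\dim M$. This distinguishes the entries for a
given group, except for those in $D_{2k}$ related by outer automorphisms. These
have nonconjugate generic stabilizers, of type $A_1^k$. Hence $H'$ is conjugate to
$H$, and $d_{v'}=\Delta_v$ for some sheet $v'$.

In each entry, the roots of a given length outside $H$ form at most one orbit of
$\pm W_H$. So in an arrow of $M$, the class $\xi$ is determined up to sign by
$W\theta$. By Lemma~\ref{lem:arrows}, $v$ and $v'$ match.
\end{proof}

\begin{Lemma}\label{lem:two}
If $\rk G=2$ and $v$, $v'$ have a common leg, then they match.
\end{Lemma}

\begin{proof}
If $H=G$, all arrows are legs, so $H'=G$. There is one vertex and one sheet, and
Lemma~\ref{lem:arrows} applies. Let $H\ne G$. From $\dim M\le\dim G+2$ we get
$0<\dim S\le2\dim H-\dim G+2$. No weight of $S$ is proportional to a root outside
$H$, and the weights on a root line of $H$, if any, form $T^*\CC^2$. This leaves
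four possibilities:
\[
\begin{array}{c|c|c}
 G&H&S\\ \hline
 A_1T_1&T&T^*\CC\\
 A_1A_1&T_1A_1&T^*\CC^2\\
 A_2&A_1T_1&T^*\CC\\
 B_2&A_1A_1&T^*\CC^2
\end{array}
\]
The same holds for $M'$. Take the base points of $M$ and $M'$ given by $v$ and $v'$.
Then $H'=H$. This is automatic in the first and last rows. It follows from
Lemma~\ref{lem:arrows} in the second. In the third, the roots of $H$ are those
orthogonal to the leg. In each row the weights of $S$ form one orbit of $\pm W_H$,
so $v$ and $v'$ have the same legs. The roots outside $H$ also form one such orbit,
so the other arrows agree by Lemma~\ref{lem:arrows}.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:match}}]
By the three lemmas we may assume that $\rk G\ge3$ and that $v$ has a leg
$(\theta,C,q(m))$. Put $x=(\theta,q(m))$. The model $M_x$ is induced from a full
model $M''$, of which $m$ is a vertex. By induction $m$ matches a sheet of
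$N^x=M''^\vee$. Let $v'$ be a sheet of $N$ adjacent to it. We show that $v$ and $v'$
have the same arrows in each rational plane $U\subset\ft^*$ containing $\theta$.

Let $s$ be generic in $U^\perp$. Let $F$ be the fixed component of $s$ through $v$. It
contains $m$. Let $N_s$ be the local model of $N$ at $s$ along $v'$. By adjacency we
can take its base point $n$ in $N^x$. The local model $F_\theta$ of $F$ at $m$ is a
fixed component of $s$ in $M_x$. The fixed component $N_s^\theta$ of $\theta$ in $N_s$
through $n$ is a local model of $N^x$. There are two cases.

Suppose that $M''$ has no arrow at $m$ on the line $U/\CC\theta$. Then $F_\theta$ is
induced from a point, so $F$ has rank one, with a sheet over $\CC\theta$ through
$m$. By the matching for $M''$, the stabilizer in $N_s^\theta$ is $\theta(\CC^\times)$.
So this is a maximal torus of the stabilizer in $N_s$. We put $U'=\CC\theta$.

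Suppose that there is such an arrow. By the matching it is also an arrow for
$N^x$. It singles out a sheet of $F_\theta$, and hence of $F$, over $U$. It also
singles out a base point of $N_s^\theta$ fixed by the subtorus of $T^\vee$ with Lie
algebra $U$. We take this point as $n$, and put $U'=U$.

In both cases the map $U'\to\fc$ given by the sheet of $F$ equals
$\kappa(\cdot,n)$. In the first case both send $\theta$ to $q(m)$. In the second, near
$\theta$ both factor through $M_x\ds G_\theta=\CC\theta\times(M''\ds G'')$, where $G''$
is the group of $M''$, and there they are determined by the common arrow. By
Proposition~\ref{prop:restr}, both $d_F$ and $\Delta_{N_s}$ are the pullback of
$d_M=\Delta_N$ by this map. Hence $N_s\cong F^\vee$, compatibly with the maps to
$\fc$.

Under this identification, $v$ and $v'$ have the common leg $(\theta,C,[\theta])$.
The torus with Lie algebra $U^\perp$ acts trivially on $F$, and the quotient of
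$G_s$ by it has rank two. By Lemma~\ref{lem:two}, $v$ and $v'$ match for the pair
$(F,N_s)$. Mapping to $\fc$, we see that they have the same arrows in $U$.
\end{proof}

\begin{Corollary}
Let $M$ be admissible.

\textup{(a)} We have $\CC[M^\vee]^{G^\vee}\cong H^*_G(M)$. The generic stabilizer
of $M^\vee$ is Langlands dual to $Z_G(T_H)/T_H$.

\textup{(b)} The duality exchanges local models and fixed components.

\textup{(c)} Either of the data $\sigma(M)$, $\gamma(M)$ determines $M$.
\end{Corollary}

\begin{proof}
Apply the construction of \S\ref{sec:dual}, \eqref{eq:locfix} and
Theorem~\ref{thm:exist} to $M^\vee$, whose dual is $M$.
\end{proof}

\section{Cotangent bundles of spherical varieties}\label{sec:sph}

In this section $X=G\times^H\mathbf N$ is a smooth affine spherical variety whose
open Borel orbit $X^\circ$ has connected stabilizers. Then $M=T^*X$ is the model
attached to $(H,0,T^*\mathbf N)$, and it is hyperspherical \cite[\S3.7]{BZSV}. The
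group $H$ is connected, since its open orbit in $G/B\times\mathbf N$ is connected
and has connected stabilizers. Modulo $2$ we have
$\Delta_M\equiv\det\mathbf N+2\rho$. So $M$ is admissible.

We recall the dual defined in \cite[\S4]{BZSV}. It is the model attached to
$(G_X^\vee,e^\dagger,S_X)$, where $G_X^\vee$ is the dual group of \cite{SV,KS}. Each
$B$-stable prime divisor $D$ has a valuation $v_D\in X_*(A)$. A color has
\emph{even sphere type} if it meets $PX^\circ$ for a parabolic $P\supset B$ such that
the quotient of $PX^\circ$ by the radical of $P$ is $\SO_{2n+1}/\SO_{2n}$, $n\ge1$, or
$G_2/\SL_3$. For factorial $X$,
\[
 S_X=\bigoplus_\theta V_\theta\oplus\bigoplus_DT^*V_{v_D}.
\]
Here $\theta$ runs over the maximal elements among the dominant conjugates of
valuations of colors of even sphere type, and $D$ over the $G$-stable prime
divisors. In general one takes a factorial torus bundle $X'\to X$, equivariant
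for a central extension of $G$ by its structure torus, and restricts $S_{X'}$.

\begin{Theorem}\label{thm:sph}
The variety $(T^*X)^\vee$ is the model attached to $(G^\vee_X,e^\dagger,S_X)$. In
particular $S_X$ is symplectic, this model is hyperspherical, and its dual is
$T^*X$.
\end{Theorem}

\begin{proof}
By \cite{Kn1,Kn2}, $A$, $L$ and $W_M$ are the torus, the Levi subgroup and the
little Weyl group of $X$. With a suitable sign of $\mu$, we have
$q(d\log\phi)=[\omega]$ for a $B$-eigenfunction $\phi$ of weight $\omega$. In each type
of \S\ref{sec:one}, the coroot $\beta^\vee$ is primitive in the root lattice of $G$.
This is the normalization of spherical roots in \cite{SV}. So $G_X^\vee$ has the
root system $\Phi$. By \cite{KS} it commutes with a principal $\SL_2$ of $L^\vee$, and
so it is conjugate to $H^\dagger$ by Proposition~\ref{prop:group}.

We reduce to factorial $X$. The variety $T^*X$ is the reduction of $T^*X'$ by a
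central torus $Z$ acting freely. A line in $\operatorname{Lie}Z$ is not an edge,
and it contains no nonzero image of a coroot, as the Levi subgroups of $X$ and
$X'$ have the same roots. So it has type $\ty0$. The spaces $R_\lambda$ for $X'$
surject onto those for $X$, and their generators do not vanish at generic points
of $\fa^*$. Hence $d_M$ is the restriction of $d_{T^*X'}$. Intersecting the group
of $(T^*X')^\vee$ with $G^\vee$ thus gives a model of Levi type with datum
$\gamma(M)$, which is $M^\vee$.

Let $X$ be factorial. Then the $v_D$ are part of a basis, and they define the
facets of the weight cone of $\CC[X]$. Let $\phi\in\CC[X]$ be a $B$-eigenfunction of
weight $\omega$. By the local structure theorem \cite{Kn2}, the open set $\phi\ne0$
is the product of the unipotent radical of $P_\omega$ and a smooth affine spherical
$G_\omega$-variety $Y$. The graph of $d\log\phi$ is $P_\omega$-stable, and it is closed
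in $T^*X$, as one sees by restricting to arcs. It follows that $M_\omega=T^*Y$.

If $\omega$ is in the interior of the cone, then $Y=A$. So no hyperplane
$\ell^\perp$ of an edge meets the interior. If $\omega$ is in the interior of the
facet of $D$, then $Y$ is induced from a variety of rank one with a single
Borel-stable divisor. By \eqref{eq:table}, $v_D$ lies in $\Theta$ exactly when this
variety is $\CC$ or an even sphere of dimension at least $4$, and then it has
multiplicity one. The variety is $\CC$ exactly when no simple root moves $D$
alone, that is, when $D$ is $G$-stable or is one of the two colors of a sphere
$S^2$. So $v_D\in\Theta$ if and only if $D$ is $G$-stable or of even sphere type.

Every edge $\ell$ is $W_M$-conjugate to some $\mathbb Qv_D$. Indeed $F_\ell=T^*X_1$
for a component $X_1$ of $X^{T_\ell}$. Let $\phi_1$ be a Borel eigenfunction on $X_1$.
As in the proof of Proposition~\ref{prop:restr}, a power of $\phi_1$ is the
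restriction of an extremal vector in $\CC[X]$. So $q(d\log\phi_1)$ lies in the image
of the weight cone. These points are Zariski dense in the image of $\ell^\perp$.
Hence a conjugate of $\ell^\perp$ meets the weight cone in a facet.

Thus $\Theta$ is the union of the orbits $\pm W_Mv_D$ over the divisors just found,
and all multiplicities are one. If $D$ is $G$-stable, the weight of its equation
is a central cocharacter of $H^\dagger$, equal to $1$ on $v_D$ and to $0$ on the other
valuations. It splits off the summand $T^*V_{v_D}$ of $S^\dagger$. The remaining
weights are the conjugates of the valuations of colors of even sphere type. No
signs are needed here, because the reflection of the sphere sends each such
valuation to the negative of one. These weights have multiplicity one, so the
highest weights of the remaining summands are the maximal dominant ones.
Therefore $S^\dagger\cong S_X$.
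\end{proof}

\end{document}
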